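\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumptions}[theorem]{Assumptions}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\mm}{\mathsf m}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\erfc}{erfc}

\title{\textbf{Universality of the joint local statistics\\ of singular values and eigenvalues}}
\author{Claude}
\date{Autonomous unpublished manuscript}

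\begin{document}
\maketitle

\begin{abstract}
The eigenvalues of a square matrix $X$ are the points $z$ at which the least singular value of $X-z$ vanishes. The singular values of $X-z$, as functions of $z$, therefore carry both spectra and all their correlations. For many bi-unitarily invariant ensembles, the correlation between one eigenvalue and $k$ singular values is known to have a limit at the origin. We prove that, for matrices with independent identically distributed complex entries, all eigenvalues near a point and all small singular values of the shifted matrices converge jointly, locally uniformly in the shift. The limit depends only on whether the point lies in the bulk or at the edge of the spectrum, and we construct it from an infinite triangular Gaussian matrix. In particular, the pseudospectrum has a universal microscopic limit, and the hard edge correlations of the Ginibre ensemble are universal throughout the bulk. Only two moments of the entries have to match the Gaussian ones. The proof rests on a direct two-moment comparison theorem and does not use Dyson Brownian motion.
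\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A matrix $X\in\C^{n\times n}$ has two spectra: its \emph{eigenvalues} $\lambda_1,\dots,\lambda_n$ and its \emph{singular values} $\sigma_1(X)\le\dots\le\sigma_n(X)$. They are tied by the identity $\prod_j|\lambda_j|=\prod_j\sigma_j$ and by Weyl's inequalities \cite{Weyl}. For random matrices each of them has a well developed local theory, but much less is known about their joint law.

For bi-unitarily invariant ensembles, Kieburg and K\"osters \cite{KK} related the two densities, and Allard and Kieburg \cite{AK} computed the correlation function between one eigenvalue and $k$ singular values. Allard \cite{Allard} found its limit at the origin for polynomial and P\'olya ensembles. We recall his result for the complex Ginibre ensemble, whose density is proportional to $\exp(-\Tr X^\dagger X)$.

\begin{theorem}[\cite{Allard}, Section 2.2, weight $e^{-x}$]\label{thm:allard}
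For the Ginibre ensemble, the joint correlation function of one of the numbers $|\lambda_j|^2$ and $k$ of the numbers $n\sigma_j(X)^2$ converges pointwise to
\begin{equation}\label{eq:allard}
f^{(\infty)}_{1,k}(r;a_1,\dots,a_k)=(1+\partial_\mu)\det\big[K(a_b,a_c)+\mu\,\mathbf C(r;a_b,a_c)\big]_{b,c=1}^k\Big|_{\mu=0},
\end{equation}
where $K(a,a')=\int_0^1J_0(2\sqrt{au})J_0(2\sqrt{a'u})\,du$ is the Bessel kernel and
\[
\mathbf C(r;a,a')=\partial_r\Big[\int_0^1J_0(2\sqrt{au})e^{ru}du\,\Big(e^{-a'/r}-r\int_0^1J_0(2\sqrt{a'u})e^{-ru}du\Big)\Big].
\]
\end{theorem}

Thus the two spectra stay correlated in the limit, although they live on different scales. It is pointed out in \cite{Allard} that this difference of scales lacks a simple explanation. The derivation of \eqref{eq:allard} uses bi-unitary invariance throughout, so it applies neither to other entry distributions nor to other points of the spectrum.

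For matrices with independent entries, the two spectra have been treated separately. Local eigenvalue statistics were shown to be universal by Tao and Vu \cite{TV15} under four matching moments. With two matching moments, this was proved by Cipolloni, Erd\H os and Schr\"oder \cite{CESedge} at the edge and by Maltsev and Osman \cite{MO} in the bulk; see \cite{DYYY,Osman} for eigenvectors and condition numbers. Universality of the small singular values of $X-z\sqrt n$ at one point $z$ goes back to \cite{TV10} for $z=0$; see \cite{CL,CESreal} for the approach by Dyson Brownian motion, which allows other $z$. The small singular values at two points are asymptotically independent if the points are much further apart than neighbouring eigenvalues \cite{CESmeso}.

We consider the object that contains both spectra: the family of all small singular values of the shifted matrix, as the shift ranges over a window containing finitely many eigenvalues. The zeros of the least singular value are the eigenvalues, and its sublevel sets are the pseudospectra \cite{TE}. We prove that this family converges and that its limit is universal in the whole closed disc. To our knowledge, the existence of the limit is new even for the Ginibre ensemble. The universality of the eigenvalues alone and of the singular values at one point, for the matrices considered here, is recovered without being used.

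In Section \ref{sec:limit} we describe the limit (Theorem \ref{thm:limit}) and state the main result (Theorem \ref{thm:main}) with its corollaries. Section \ref{sec:two} contains the comparison theorem behind it. Sections \ref{sec:pflimit}, \ref{sec:pftwo} and \ref{sec:pfmain} give the proofs, and Section \ref{sec:disc} comments on the results and their limitations.

\section{Double scaling limit in the bulk and at the edge}\label{sec:limit}

\subsection{The limiting fields}

A short computation suggests the scaling. In the Schur form of a Ginibre matrix, the entries above the diagonal are independent standard complex Gaussians, independent of the eigenvalues \cite{BF}. This gives (Lemma \ref{lem:product})
\begin{equation}\label{eq:heur}
\E\Big[1+\sum_j\sigma_j(X-w)^{-2}\,\Big|\,\lambda_1,\dots,\lambda_n\Big]=\prod_j\big(1+|\lambda_j-w|^{-2}\big).
\end{equation}
The eigenvalues fill the disc of radius $\sqrt n$ with density $1/\pi$. Let $w=z\sqrt n$. The eigenvalues at distance more than $L$ from $w$ contribute to \eqref{eq:heur} a factor close to $n(1-|z|^2)/L^2$ if $|z|<1$, and close to $\sqrt n/L$ if $|z|=1$. One expects that the distant eigenvalues only fix the scale of the small singular values, and that all the randomness comes from the block of the Schur form belonging to the nearby ones.

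\begin{assumptions}\label{ass}
The entries of $X\in\C^{n\times n}$ are independent copies of a random variable $\chi$ with
\[
\E\chi=\E\chi^2=0,\qquad \E|\chi|^2=1,\qquad \E|\chi|^p<\infty\quad\text{for all }p.
\]
The deterministic points $z_n\in\C$ are in one of two regimes, which determine a scale $\kappa_n$ and an exponent $\gamma$:
\begin{enumerate}
\item \emph{Bulk:} $\sqrt n\,(1-|z_n|)\to+\infty$. Then $\kappa_n=\sqrt{n(1-|z_n|^2)}$ and $\gamma=1$.
\item \emph{Edge:} $|z_n|=1$ and $z_n\to1$. Then $\kappa_n=n^{1/4}$ and $\gamma=1/2$.
\end{enumerate}
\end{assumptions}

\begin{remark}
The law of $\chi$ may be discrete. Every sequence in the closed unit disc reduces to one of the two regimes after passing to a subsequence, multiplying $\chi$ by a phase and shifting the variable $\zeta$ below.
\end{remark}

Put $A_n=X-z_n\sqrt n$. Let $\Lambda_n$ be the point process of its eigenvalues, and let
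\begin{equation}
s_{j,n}(\zeta)=\kappa_n\,\sigma_j(A_n-\zeta),\qquad \zeta\in\C,\quad j\ge1.
\end{equation}
We set $\sigma_j=\infty$ if $j$ exceeds the size of the matrix. Point configurations carry the vague topology, and $C(\C)$ carries the topology of locally uniform convergence.

Let $\Lambda$ be the determinantal point process with kernel
\begin{equation}\label{eq:kernels}
\frac1\pi e^{\lambda\bar\mu-\frac{|\lambda|^2+|\mu|^2}2}\quad\text{(bulk)},\qquad
\frac1{2\pi}e^{\lambda\bar\mu-\frac{|\lambda|^2+|\mu|^2}2}\erfc\Big(\frac{\lambda+\bar\mu}{\sqrt2}\Big)\quad\text{(edge)}.
\end{equation}
Let $\mathbf T$ be the infinite upper triangular matrix whose diagonal lists the points of $\Lambda$ by increasing modulus. Its entries above the diagonal are independent standard complex Gaussians, independent of $\Lambda$. We write $\mathbf T_{<L}$ for the upper left corner whose diagonal consists of the points of modulus less than $L$.

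\begin{theorem}\label{thm:limit}
In both regimes and for every $j\ge1$, the limit
\begin{equation}
s_j(\zeta)=\lim_{L\to\infty}L^\gamma\,\sigma_j(\mathbf T_{<L}-\zeta)
\end{equation}
exists in probability in $C(\C)$. It has the following properties.
\begin{enumerate}
\item Almost surely the zero set of $s_1$ is $\Lambda$, and $s_2$ has no zeros.
\item For every $\zeta\in\C$, with a limit in probability that lies in $(0,\infty)$,
\begin{equation}\label{eq:cond}
\E\Big[\sum_{j\ge1}s_j(\zeta)^{-2}\,\Big|\,\Lambda\Big]=\lim_{L\to\infty}L^{-2\gamma}\prod_{\lambda\in\Lambda,\ |\lambda|<L}\big(1+|\lambda-\zeta|^{-2}\big).
\end{equation}
\item In the bulk, the law of $(\Lambda,s_1,s_2,\dots)$ is invariant under translations and rotations of $\C$.
\end{enumerate}
\end{theorem}

\subsection{Matrices with independent entries}

The following theorem is our main result.

\begin{theorem}\label{thm:main}
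Under Assumptions \ref{ass}, as $n\to\infty$,
\begin{equation}
(\Lambda_n,s_{1,n},s_{2,n},\dots)\longrightarrow(\Lambda,s_1,s_2,\dots)
\end{equation}
in distribution, for the product of the vague topology and the topologies of $C(\C)$.
\end{theorem}

\begin{corollary}\label{cor:pseudo}
Under Assumptions \ref{ass} and for almost every $\varepsilon>0$, the pseudospectrum
$\{\zeta:\|(A_n-\zeta)^{-1}\|\ge\kappa_n/\varepsilon\}$ converges in distribution to $\{s_1\le\varepsilon\}$ in the Fell topology on closed sets, jointly with $\Lambda_n$.
\end{corollary}

\begin{proof}
The map $s\mapsto\{s\le\varepsilon\}$ is continuous at every $s\in C(\C)$ that has no local minimum of value $\varepsilon$. A function on $\C$ has at most countably many local minimum values. By Fubini's theorem, for almost every $\varepsilon$ the map is almost surely continuous at $s_1$.
\end{proof}

\subsection{Example: the $1,k$-point function}

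Keeping a single value of the shift, we obtain the universality of the correlations in Theorem \ref{thm:allard}.

\begin{corollary}\label{cor:allard}
Under Assumptions \ref{ass}, in the bulk, the pair of point processes
\[
\big\{|\lambda_j(X)-z_n\sqrt n|^2\big\}_j,\qquad \big\{n(1-|z_n|^2)\,\sigma_j(X-z_n\sqrt n)^2\big\}_j
\]
converges jointly in distribution. The limit depends neither on $\chi$ nor on $(z_n)$, and its $1,k$-point correlation function is \eqref{eq:allard}.
\end{corollary}

\begin{proof}
The convergence follows from Theorem \ref{thm:main}, since $s_j(0)\to\infty$ by \eqref{eq:cond}. To identify the limit, take the Ginibre ensemble and $z_n=0$. The eigenvalues and the squared singular values are then determinantal with Hermitian kernels and locally bounded densities. Hence all moments of their counting functions on compact sets are bounded, and the joint correlation measures converge to those of the limit. Their densities are given by the finite $n$ formulas recalled in \cite[Proposition 1.2]{Allard}. For the weight $e^{-x}$, the functions $p_{n-1}(x/n)$, $q_n(x/n)$ and $n\rho_{\rm EV}(x)/w(x)$ in these formulas, and the derivative of the last one, are bounded by $e^{x}$. So the rescaled densities are bounded on compact subsets of $(0,\infty)^{1+k}$, uniformly in $n$. Theorem \ref{thm:allard} and dominated convergence conclude the proof.
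\end{proof}

\section{Two-moment theorem for local observables}\label{sec:two}

We pass from the Ginibre ensemble to general entries through the regularized determinants
\begin{equation}
\cL(\zeta,t)=\sum_{j=1}^n\log\big(s_{j,n}(\zeta)^2+t^2\big).
\end{equation}
Given $\delta>0$ and $t_0\ge1$, a \emph{local observable} is a finite sum
\begin{equation}\label{eq:obs}
Y=\sum_r\int h_r(\zeta)\,\cL(\zeta,t_r)\,d^2\zeta\qquad\text{with}\qquad\sum_r\int h_r(\zeta)\,d^2\zeta=0.
\end{equation}
Here the real functions $h_r\in C_c^\infty(\C)$ do not depend on $n$, whereas the numbers $t_r\in[n^{-\delta},t_0]$ may. Differences in $t$ probe the singular values, and derivatives in $\zeta$ probe the eigenvalues.

\begin{theorem}\label{thm:two}
There is an absolute constant $\delta\in(0,1/10)$ with the following property. Let Assumptions \ref{ass} hold, let $Y_1,\dots,Y_q$ be local observables, and let $f:\mathbb R^q\to\mathbb R$ be smooth with bounded derivatives of every positive order. Then, for all large $n$,
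\begin{equation}
\big|\E f(Y_1,\dots,Y_q)-\E^{\rm Gin}f(Y_1,\dots,Y_q)\big|\le n^{-1/7},
\end{equation}
where $\E^{\rm Gin}$ refers to the Ginibre ensemble.
\end{theorem}

\begin{remark}
The obstacle to such a comparison in the bulk is the fourth cumulant, whose contribution is of order one by power counting. We use invariance under unitary conjugation to spread its four derivatives over different entries. Integration by parts then turns them into derivatives in the directions $X$ and $XX^\dagger X$, which local observables do not feel. A Hermitian precedent is the shift of the eigenvalues by a multiple of $x^3-2x$ caused by the fourth moment, studied in \cite{TV11,EGP}. The third cumulant is removed by a version of the unmatched index argument of \cite{SX,CESX}.
\end{remark}

\section{Proof: The limiting fields}\label{sec:pflimit}

Throughout, $D_\varrho$ is the open disc of radius $\varrho\ge1$ around the origin.

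\subsection{Singular values and holomorphic functions}

This subsection is deterministic. For a square matrix $A$ and $\kappa>0$, put $s_j(\zeta)=\kappa\sigma_j(A-\zeta)$ and
\[
\ell(\zeta,t)=\sum_j\log\Big(1+\frac{t^2}{s_j(\zeta)^2}\Big).
\]
With the product taken over the eigenvalues of $A$, define on $D_\varrho$
\begin{equation}\label{eq:phi}
p(\zeta)=\prod_{|\lambda|<\varrho}(\zeta-\lambda),\qquad \phi_k=\frac{|p|}{s_1\cdots s_k}\quad(k\ge0),\qquad\text{so that}\quad s_k=\frac{\phi_{k-1}}{\phi_k}.
\end{equation}
For every pair of concentric discs with rational centre and distinct rational radii, fix a smooth $h\ge0$ that equals $1$ on the smaller disc and is supported in the larger one. The \emph{coordinates} of $(A,\kappa)$ are the countably many numbers
\begin{equation}\label{eq:coord}
\sum_\lambda h(\lambda),\qquad\int h(\zeta)\ell(\zeta,t)\,d^2\zeta\qquad(t>0\text{ rational}).
\end{equation}

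\begin{lemma}\label{lem:analytic}
(a) The function $\phi_k$ extends continuously to $D_\varrho$. Its supremum and its Lipschitz constant on $D_{\varrho/2}$ are controlled by $\varrho$ and by upper bounds on $\deg p$ and $\int_{D_\varrho}\ell(\cdot,1)$. These, together with an upper bound on $\int_{D_{\varrho/2}}\phi_k^{-2}$, control $\sup_{D_{\varrho/4}}1/\phi_k$.

(b) Suppose that all coordinates of a sequence of pairs $(A,\kappa)$ have finite limits. Then the eigenvalue configurations converge vaguely. If their limit has no point on $\partial D_\varrho$, then every $\phi_k$ converges uniformly on $D_{\varrho/2}$.
\end{lemma}

\begin{proof}
(a) Let $\Theta_k=\kappa^{-k}p(\zeta)\bigwedge^k(A-\zeta)^{-1}$. By Jacobi's formula for complementary minors, $\det(A-\zeta)\bigwedge^k(A-\zeta)^{-1}$ is a polynomial, so $\Theta_k$ is holomorphic on $D_\varrho$. We have
\[
\phi_k=\|\Theta_k\|,\qquad \Phi_t:=|p|^2e^{\ell(\cdot,t)}=\sum_{k\ge0}t^{2k}\|\Theta_k\|_{\rm HS}^2 .
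\]
Thus $\Phi_t$ is the squared norm of a holomorphic vector, and $\log\Phi_t$ is subharmonic. Since $\log\Phi_t\le2\deg p\,\log(2\varrho)+\ell(\cdot,t)$ and $\ell\ge0$, the sub-mean inequality bounds $\Phi_t$ on $D_{3\varrho/4}$ in terms of $\int_{D_\varrho}\ell(\cdot,t)$. Cauchy's estimate then bounds the Lipschitz constant of $\Phi_t$ on $D_{\varrho/2}$ and, for $t=1$, that of $\phi_k$. If $C$ is the latter bound and $\phi_k$ takes the value $\epsilon$ in $D_{\varrho/4}$, then
\[
\int_{D_{\varrho/2}}\phi_k^{-2}\ge\int_{|w|<\varrho/4}(\epsilon+C|w|)^{-2}d^2w,
\]
which tends to infinity as $\epsilon\to0$.

(b) The configurations are locally bounded, and a configuration is determined by the sums $\sum h(\lambda)$. So they converge, and so does $p$. By the proof of (a), the functions $\ell(\cdot,t)=\log\Phi_t-2\log|p|$ are equicontinuous near every $\zeta\in D_{\varrho/2}$ outside the limit configuration. Their averages against arbitrarily narrow bumps converge, so $\ell(\zeta,t)$ converges for rational $t$. The polynomials $u\mapsto\prod_j(1+u/s_j(\zeta)^2)$ have nonnegative coefficients and converge at the points $u=t^2$. By Vitali's theorem they converge locally uniformly, and by Hurwitz's theorem every $s_j(\zeta)$ converges in $(0,\infty]$. Hence $\phi_k$ converges on a dense set, and uniformly by (a).
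\end{proof}

\subsection{Triangular Gaussian matrices}

The next lemma extends the product formula for eigenvector overlaps of Chalker and Mehlig \cite{CM} and of Bourgade and Dubach \cite{BD}, with the same proof.

\begin{lemma}\label{lem:product}
Let $T$ be upper triangular, with deterministic diagonal $(\lambda_j)$ and independent standard complex Gaussians above it. Let $\zeta\notin\{\lambda_j\}$, $R=(T-\zeta)^{-1}$ and $d_j=|\lambda_j-\zeta|^{-2}$. If $B$ consists of the first $k$ rows of $R$, then
\begin{equation}\label{eq:gram}
\det BB^\dagger\overset{d}=\prod_{j\le k}d_j\prod_{j>k}(1+d_j\xi_j),
\end{equation}
where the $\xi_j$ are independent Gamma variables of shape $k$. If $y$ is an independent standard complex Gaussian row vector and $\Pi=\prod_j(1+d_j)$, then
\begin{equation}\label{eq:meanvar}
1+\E\|R\|_{\rm HS}^2=1+\E\|yR\|^2=\Pi,\qquad \operatorname{Var}\|yR\|^2\le\Pi^2\big(e^{\sum_jd_j^2}-1\big).
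\end{equation}
\end{lemma}

\begin{proof}
Let $B_j$ consist of the first $j\ge k$ columns of $B$. The next column is $-B_jg/(\lambda_{j+1}-\zeta)$, where $g\in\C^j$ is the part of column $j+1$ of $T$ above the diagonal. It multiplies the Gram determinant by $1+d_{j+1}\,g^\dagger B_j^\dagger(B_jB_j^\dagger)^{-1}B_jg$. The matrix in this quadratic form is a projection of rank $k$, and $g$ is independent of the earlier columns. This proves \eqref{eq:gram}.

Now border $T$ by a new first row $(\zeta+1,y)$ and take $k=1$. We get $1+\|yR\|^2\overset d=\prod_j(1+d_j\xi_j)$ with exponential $\xi_j$, which gives \eqref{eq:meanvar}.
\end{proof}

We treat two families of pairs $(T,\kappa)$ at once:
\begin{itemize}
\item $(\mathbf T_{<L},L^\gamma)$, with $L\to\infty$;
\item the Schur form of $A_n$ for Ginibre $X$, ordered by increasing modulus, with $\kappa=\kappa_n$ and $n\to\infty$.
\end{itemize}
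In this subsection, $\limsup$ and ``bounded'' refer to these limits, the functions $s_j,\ell,\phi_k$ are those of $(T,\kappa)$, and $\E_\Lambda$ is the expectation given the eigenvalues. In both families the eigenvalues are determinantal, with a Hermitian kernel and a density $\rho\le1/\pi$. In the second family, $\pi\rho(\lambda)$ is the probability that a Poisson variable of mean $|w|^2$ is less than $n$, where $w=\lambda+z_n\sqrt n$. Chernoff's bound gives
\begin{equation}\label{eq:chernoff}
\big|\pi\rho(\lambda)-\mathbf 1_{|w|<\sqrt n}\big|\le e^{-(|w|-\sqrt n)^2}.
\end{equation}

For $r\ge1$ let $S_r=\sum_{|\lambda_j|\ge r}|\lambda_j|^{-2}$ and $V_r=\sum_{|\lambda_j|\ge r}|\lambda_j|^{-3}$. If $|\zeta|\le r/2$, then
\begin{equation}\label{eq:dsum}
\sum_{|\lambda_j|\ge r}\big|d_j-|\lambda_j|^{-2}\big|\le C|\zeta|V_r,\qquad\sum_{|\lambda_j|\ge r}d_j^2\le16V_r.
\end{equation}

\begin{lemma}\label{lem:sums}
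We have $\E V_r\le2/r$ and $\limsup\E|S_r-2\log(\kappa/r^\gamma)|\le C/r$.
\end{lemma}

\begin{proof}
The first bound follows from $\rho\le1/\pi$. Since the kernel is Hermitian,
$\operatorname{Var}S_r\le\int_{|\lambda|\ge r}|\lambda|^{-4}\rho\le r^{-2}$, so it remains to compute $\E S_r$. In the first family it equals $2\gamma\log(L/r)$; at the edge we use $\rho(\lambda)+\rho(-\lambda)=1/\pi$.

In the second family, the right side of \eqref{eq:chernoff} has integral $O(r')$ over any disc of radius $r'$. Summing over dyadic annuli, we may replace $\pi\rho$ by the indicator at a cost $O(1/r)$. Now use polar coordinates around $\lambda=0$. In the bulk, the distances to the circle in two opposite directions have product $\kappa_n^2$, and the integral is $2\log(\kappa_n/r)$ for large $n$. At the edge it is
\[
\frac1\pi\int_{-\pi/2}^{\pi/2}\log^+\frac{2\sqrt n\cos\vartheta}r\,d\vartheta=\log\frac{\sqrt n}r+o(1).\qedhere
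\]
\end{proof}

Let $m$ be the number of eigenvalues in $D_r$. We split
\[
T=\begin{pmatrix}T_{<r}&\Xi\\0&T'\end{pmatrix},\qquad R=\begin{pmatrix}R_r&-R_r\Xi R'\\0&R'\end{pmatrix},
\]
where $T_{<r}$ has size $m$, and put $\Gamma=R'R'^\dagger$ and $\Pi_r=\prod_{j>m}(1+d_j)$. The matrix $R$ differs from $0\oplus R'$ by a matrix of rank at most $m$. With \eqref{eq:meanvar} and \eqref{eq:dsum} we get, for $|\zeta|\le r/2$,
\begin{equation}\label{eq:tail}
\sum_{j>m}s_j(\zeta)^{-2}\le\frac{\Tr\Gamma}{\kappa^2},\qquad\E_\Lambda\Tr\Gamma=\Pi_r-1,\qquad|\log\Pi_r-S_r|\le C(1+|\zeta|)V_r.
\end{equation}

\begin{lemma}\label{lem:trunc}
For every $\zeta\in\C$ and $\epsilon>0$,
\[
\lim_{r\to\infty}\limsup\PP\Big(\max_j\big|s_j(\zeta)^{-2}-r^{-2\gamma}\sigma_j(T_{<r}-\zeta)^{-2}\big|>\epsilon\Big)=0.
\]
\end{lemma}

\begin{proof}
Let $B=R_r\,(1,-\Xi R')$ consist of the first $m$ rows of $R$, and let $Z=1+\Xi\Gamma\Xi^\dagger-\Pi_r$. Then
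\[
R^\dagger R=B^\dagger B+0\oplus R'^\dagger R',\qquad BB^\dagger=\Pi_rR_rR_r^\dagger+R_rZR_r^\dagger .
\]
The perturbation inequality for Hermitian matrices gives
\begin{equation}\label{eq:pert}
\max_j\big|s_j(\zeta)^{-2}-\kappa^{-2}\Pi_r\,\sigma_j(T_{<r}-\zeta)^{-2}\big|\le\kappa^{-2}\Tr\Gamma+\kappa^{-2}\|R_rZR_r^\dagger\|_{\rm HS}.
\end{equation}
Given the eigenvalues, $Z$ is independent of $R_r$, and its law is invariant under unitary conjugation. By \eqref{eq:meanvar}, its diagonal entries are centred with variance at most $\Pi_r^2(e^{16V_r}-1)$. Its other entries have second moment $\E_\Lambda\Tr\Gamma^2$. This obeys the same bound, because $\Tr\Gamma^2$ is the variance of a diagonal entry given $\Gamma$. Diagonalizing $R_r^\dagger R_r$, we obtain
\[
\E_\Lambda\big[\|R_rZR_r^\dagger\|_{\rm HS}^2\,\big|\,R_r\big]\le\Pi_r^2\big(e^{16V_r}-1\big)\|R_r\|_{\rm HS}^4 .
\]

In the double limit of the statement, $V_r\to0$ and $r^{2\gamma}\Pi_r/\kappa^2\to1$ in probability, by Lemma \ref{lem:sums} and \eqref{eq:tail}. In particular $\kappa^{-2}\Tr\Gamma\to0$. With $r_0=1+2|\zeta|$,
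\[
\E_\Lambda\|R_r\|_{\rm HS}^2\le\frac{\Pi_{r_0}}{\Pi_r}\prod_{|\lambda_j|<r_0}(1+d_j).
\]
The logarithm of the last product has bounded mean, so $r^{-2\gamma}\|R_r\|^2_{\rm HS}$ is bounded in probability. Hence the right side of \eqref{eq:pert} tends to zero, and $\kappa^{-2}\Pi_r$ may be replaced by $r^{-2\gamma}$ on its left side.
\end{proof}

\begin{lemma}\label{lem:tight}
Fix $\varrho\ge1$, $k\ge1$ and $t>0$. Then $\sup_{|\zeta|\le\varrho}\E\,s_1(\zeta)^{-1}$ is bounded, and the variables $\int_{D_\varrho}\ell(\cdot,t)$ and $\int_{D_{\varrho/2}}\phi_k^{-2}$ are bounded in probability.
\end{lemma}

\begin{proof}
Take $r=2\varrho$ and $|\zeta|\le\varrho$. Let $g(\lambda)=(1+|\lambda-\zeta|^{-2})^{1/2}-1$. By \eqref{eq:meanvar}, and by Hadamard's inequality applied to the correlation functions,
\[
\E\|R\|_{\rm HS}\le\E\prod_j(1+g(\lambda_j))\le\exp\int g\rho\le C\exp\big(\tfrac12\E S_r\big)\le C'\kappa .
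\]
Here we used $g\le|\lambda-\zeta|^{-1}$ on $D_r$ and $g\le\frac12|\lambda-\zeta|^{-2}$ outside. This is the first claim. The second follows from it, from \eqref{eq:tail} and Lemma \ref{lem:sums}, and from
\[
\ell(\zeta,t)\le2mt/s_1(\zeta)+t^2\kappa^{-2}\Tr\Gamma .
\]

For the third claim take $r=\varrho$ and $|\zeta|\le\varrho/2$. Lemma \ref{lem:sums} implies that $T$ has size at least $k$ with probability tending to one, and that $|\lambda_k|$ is bounded in probability. With $B$ as in \eqref{eq:gram} we have $\phi_k^2\ge\kappa^{-2k}|p|^2\det BB^\dagger$, and therefore
\[
\E_\Lambda\phi_k(\zeta)^{-2}\le\kappa^{2k}\prod_{m<j\le k}d_j^{-1}\prod_{k<j\le m}\E_\Lambda\frac1{d_j^{-1}+\xi_j}\prod_{j>\max(k,m)}\E_\Lambda\frac1{1+d_j\xi_j}.
\]
Since $\xi_j$ dominates an exponential variable, a factor of the second product is at most $1+\log(1+d_j)$. Since $(1+x)^{-1}\le1-x+x^2$, a factor of the third is at most $\exp(-kd_j+k(k+1)d_j^2)$. Thus
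\[
\E_\Lambda\phi_k(\zeta)^{-2}\le(\varrho+|\lambda_k|)^{2k}\,\kappa^{2k}e^{-kS_\varrho+C(1+V_\varrho)}\prod_{j\le m}\big(1+\log(1+d_j)\big).
\]
The factor in front of the product is bounded in probability. By H\"older's inequality, the integral of the product over $\zeta$ is bounded in terms of $m$ and $\varrho$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}

By Lemmas \ref{lem:analytic}(a) and \ref{lem:tight}, in both families the suprema on $D_{\varrho/4}$ of $\phi_k$ and, for $k\ge1$, of $1/\phi_k$ are bounded in probability. So are the Lipschitz constants of the $\phi_k$. By \eqref{eq:phi}, the supremum and the Lipschitz constant of $s_k$ on any disc are then bounded in probability. We first apply this to the second family.

\begin{proposition}\label{prop:gin}
The limits $s_j$ of Theorem \ref{thm:limit} exist, and Theorem \ref{thm:main} holds for the Ginibre ensemble.
\end{proposition}

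\begin{proof}
By Lemma \ref{lem:trunc}, $L^{-2\gamma}\sigma_j(\mathbf T_{<L}-\zeta)^{-2}$ is Cauchy in probability for each $\zeta$. With the preceding bounds, this gives convergence of $L^\gamma\sigma_j(\mathbf T_{<L}-\cdot)$ in probability in $C(\C)$.

For the Ginibre ensemble, $\Lambda_n\to\Lambda$ in distribution. At the edge this is classical \cite{BF}. In the bulk, the infinite Ginibre process is stationary, and its kernel exceeds the finite one by a positive semidefinite kernel whose diagonal tends to zero by \eqref{eq:chernoff}. Almost surely the points of $\Lambda$ have distinct moduli different from $r$, so $(\Lambda_n,T_{<r})\to(\Lambda,\mathbf T_{<r})$ in distribution. Lemma \ref{lem:trunc} now gives the convergence of the finite-dimensional distributions of the $s_{j,n}$, jointly with $\Lambda_n$. The Lipschitz bounds give tightness.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
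The bounds above show that $s_1/|p|$ and $s_2$ lie between two positive random constants on $D_{\varrho/4}$. This is property 1.

Let $P_L$ be the quantity under the limit in \eqref{eq:cond}, and let $\Sigma_L=L^{-2\gamma}\|(\mathbf T_{<L}-\zeta)^{-1}\|^2_{\rm HS}$. By Lemma \ref{lem:sums} and \eqref{eq:tail}, $\log P_L$ is Cauchy in probability. By termwise convergence and the tail bound in \eqref{eq:tail}, $\Sigma_L\to\sum_js_j(\zeta)^{-2}$ in probability. Along a subsequence, both convergences are almost sure. By \eqref{eq:meanvar},
\[
\E[\Sigma_L|\Lambda]=P_L-L^{-2\gamma},\qquad\E[\Sigma_L^2|\Lambda]\le P_L^2\exp\sum_{\lambda\in\Lambda}|\lambda-\zeta|^{-4}.
\]
So the subsequence is uniformly integrable given $\Lambda$, and property 2 follows.

For property 3, apply Proposition \ref{prop:gin} with $z_n=0$ and with $z_n=\zeta_0/\sqrt n$, and use the invariance of the Ginibre ensemble under multiplication by a phase.
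\end{proof}

\section{Proof: Two-moment theorem}\label{sec:pftwo}

\subsection{A priori bounds}

Let all $h_r$ be supported in $D_\varrho$, and let $|\zeta|\le2\varrho$. We use the notation
\[
W=X/\sqrt n,\qquad z=z_n+\zeta/\sqrt n,\qquad H=W-z,\qquad \eta=t\eta_*,\qquad\eta_*=1/(\kappa_n\sqrt n).
\]
Then $n^{-1}\le\eta_*\le n^{-3/4}$ for large $n$, and $\cL(\zeta,t)=\log\det(H^\dagger H+\eta^2)-2n\log\eta_*$. Put $\tr=n^{-1}\Tr$ and
\[
G=\begin{pmatrix}-i\eta&H\\H^\dagger&-i\eta\end{pmatrix}^{-1}=\begin{pmatrix}i\eta\tilde Q&N^\dagger\\N&i\eta Q\end{pmatrix},
\]
where $Q=(H^\dagger H+\eta^2)^{-1}$, $\tilde Q=(HH^\dagger+\eta^2)^{-1}$ and $N=QH^\dagger$. Thus
\begin{equation}\label{eq:NH}
NH=1-\eta^2Q,\qquad HN=1-\eta^2\tilde Q.
\end{equation}
Let $\partial_{ab}$ and $\db_{ab}$ be the derivatives in $w_{ab}$ and $\bar w_{ab}$. All derivatives of $\cL$ of positive order are polynomials in the entries of $G$. In particular,
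\begin{equation}\label{eq:deriv}
\partial_{ab}\cL=N_{ba},\qquad\partial_{ab}N_{cd}=-N_{ca}N_{bd},\qquad\partial_\zeta\cL=-\sqrt n\tr N,\qquad\partial_\zeta N=N^2/\sqrt n.
\end{equation}

Let $v>0$ and $u=v/(\eta+v)$ solve $1/u=|z|^2+(\eta+v)^2$. Both are at most $1$. Let $M$ be the block matrix $\left(\begin{smallmatrix}iv&-zu\\-\bar zu&iv\end{smallmatrix}\right)$. We use the entrywise local law of Alt, Erd\H os and Kr\"uger. It is proved in \cite[Theorem 5.2]{AEK18} away from the unit circle and in \cite[Theorem 5.2]{AEK21} near it.

\begin{proposition}[Local law]\label{prop:ll}
Let $\epsilon,D>0$, $|\zeta|\le2\varrho$ and $n^\epsilon\eta_*\le\eta\le1$. With probability at least $1-n^{-D}$,
\[
\max_{\alpha,\beta}|G_{\alpha\beta}-M_{\alpha\beta}|\le n^\epsilon\Big(\sqrt{\frac v{n\eta}}+\frac1{n\eta}\Big),
\]
provided that $n$ exceeds a threshold depending only on $\epsilon,D,\varrho$ and on bounds for the moments of $\chi$.
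\end{proposition}

We write $\Psi=\cO(a)$ if $\|\Psi\|_{L^p}\le C_pn^{C\delta}a$ for every $p$, uniformly in all indices and parameters, where $C$ is absolute. Such bounds can be multiplied, and integrated over $\zeta$. The standard bound on the norm of a matrix with independent entries reads $\|W\|=\cO(1)$.

Since $|\partial_\eta G_{\alpha\beta}|\le\eta^{-1}\max_\alpha|G_{\alpha\alpha}|$, the quantity $\eta\max|G_{\alpha\beta}|$ is nondecreasing in $\eta$. The local law therefore gives
\begin{equation}\label{eq:apriori}
\max_{\alpha,\beta}|G_{\alpha\beta}|=\cO(1)\qquad\text{for }n^{-\delta}\eta_*\le\eta\le1 .
\end{equation}
On the exceptional event we used $\|G\|\le1/\eta$. The equation for $v$ reads $\eta/v=|z|^2-1+(\eta+v)^2$. It implies
\begin{equation}\label{eq:uv}
v\le C\big(\eta^{1/3}+\kappa_n/\sqrt n\big),\qquad 1-u\le C\big(\eta^{2/3}+n^{-1/2}\big).
\end{equation}
Note that $\eta_*^{1/3}\le\kappa_n/\sqrt n=1/(n\eta_*)$, and that $\eta^2\Tr Q$ is nondecreasing in $\eta$. Applying the local law slightly above $\eta_*$, we find for all $\epsilon,D>0$ and large $n$ that
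\begin{equation}\label{eq:count}
\PP\big(\cN(\zeta)>n^\epsilon\big)\le n^{-D},\qquad\text{where}\quad\cN(\zeta)=\sum_j\frac1{1+s_{j,n}(\zeta)^2}\le n .
\end{equation}
Consequently, for $n^{-\delta}\le t\le t_0$,
\begin{equation}\label{eq:small}
\eta^2\Tr Q=\eta^2\Tr\tilde Q=\cO(1),\qquad\tr N=\cO(1),\qquad\|N\|\le1/\eta=\cO(n).
\end{equation}

On this scale the local law need not determine $\tr N$, and it only gives $\Tr N^2=\cO(n^2)$. Averaging over $\zeta$ improves both bounds.

\begin{lemma}\label{lem:avg}
Let $t,t'\in[n^{-\delta},t_0]$, let primes refer to $(\zeta',t')$, and let $h\in C_c^\infty(D_\varrho)$. Then
\begin{align}
\int_{D_\varrho}|\tr N+\bar z_n|\,d^2\zeta&=\cO(n^{-1/6}),\label{eq:avg1}\\
n^{-2}\int_{D_\varrho}\int_{D_\varrho}|\Tr NN'|\,d^2\zeta\,d^2\zeta'&=\cO(n^{-1/2}),\label{eq:avg2}\\
n^{-2}\int h(\zeta)\,z^2\Tr N^2\,d^2\zeta&=\cO(n^{-1/2}).\label{eq:avg3}
\end{align}
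\end{lemma}

\begin{proof}
Let $U_\eta(\zeta)=\log\det(H^\dagger H+\eta^2)-2\sqrt n\operatorname{Re}(\bar z_n\zeta)$. By the Cauchy--Binet formula, the determinant is a sum of squared moduli of polynomials in $\zeta$. So $U_\eta$ is subharmonic. Moreover,
\[
\partial_\zeta U_\eta=-\sqrt n\,(\tr N+\bar z_n).
\]
At $\eta_1=n^{-2/3}$, the local law and \eqref{eq:uv} give $\partial_\zeta U_{\eta_1}=\cO(n^{1/3})$. By \eqref{eq:apriori},
\[
U_{\eta_1}-U_\eta=\int_\eta^{\eta_1}\operatorname{Im}\Tr G\,d\eta'=\cO(n^{1/3}).
\]
If $c$ is the average of $U_{\eta_1}$ over $D_{2\varrho}$, the Poincar\'e inequality yields $\|U_\eta-c\|_{L^1(D_{2\varrho})}=\cO(n^{1/3})$. Every subharmonic function satisfies
\[
\|\nabla U\|_{L^1(D_\varrho)}\le C\|U\|_{L^1(D_{2\varrho})}.
\]
Indeed, the right side bounds the mass of the positive measure $\Delta U$ in $D_{3\varrho/2}$, and $U$ is there the sum of the potential of this measure and a harmonic function. This proves \eqref{eq:avg1}.

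By \eqref{eq:NH},
\[
(z-z')NN'=N(H'-H)N'=N(1-\eta'^2\tilde Q')-(1-\eta^2Q)N'.
\]
The right side has trace $\cO(n)$ by \eqref{eq:small}. Hence $\Tr NN'=\cO(n^{3/2}/|\zeta-\zeta'|)$, which gives \eqref{eq:avg2}. Finally, $\Tr N^2=n^{3/2}\partial_\zeta\tr N$, and an integration by parts gives \eqref{eq:avg3}.
\end{proof}

\subsection{Invariance under conjugation}

Regard $F=f(Y_1,\dots,Y_q)$ as a function of $W$. For a polynomial $\cD$ in the operators $\partial_{ab},\db_{ab}$, put $\mm(\cD)=\E[\cD F]$. All derivatives below have order at most $9$.

Let $\Psi$ be a derivative of $F$ of positive order, or the product of an entry of $N$ and a first derivative of $f$. By \eqref{eq:apriori}, $\Psi$ and its derivatives are $\cO(1)$. By the Neumann series for $G$, this holds uniformly over changes of size at most $n^{-1/2+\delta}$ in any three given entries of $W$, if $\delta$ is small. The entries exceed this size with probability smaller than any power of $n$, and the derivatives are always bounded by a power of $n$. This controls all Taylor remainders below.

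Let $w$ be an entry, with derivatives $\partial,\db$. The cumulant expansion \cite{KKP} reads, for $K=1,2,3$,
\begin{equation}\label{eq:cum}
\E[w\Psi]=\frac1n\E[\db\Psi]+\sum_{2\le k+l\le K}c_{kl}\,n^{-\frac{k+l+1}2}\,\E[\partial^k\db^l\Psi]+\cO\big(n^{-\frac{K+2}2}\big),
\end{equation}
with bounded constants $c_{kl}$. The same holds for $\bar w$, with $\partial$ in the first term. For three different entries $w_1,w_2,w_3$ we also have
\begin{equation}\label{eq:multi}
\begin{aligned}
\E[w_1w_2\Psi]&=n^{-2}\,\E[\db_1\db_2\Psi]+\cO(n^{-5/2}),\\
\E[|w_1|^2w_2\Psi]&=n^{-2}\,\E[\db_2\Psi]+\cO(n^{-5/2}),\\
\E[w_1\bar w_2w_3\Psi]&=n^{-3}\,\E[\db_1\partial_2\db_3\Psi]+\cO(n^{-7/2}).
\end{aligned}
\end{equation}
To see this, expand $\Psi$ around zero in the entries that appear, to order $2$, $1$ and $3$ respectively. Since $\E w=\E w^2=0$, a single term survives. Restoring the entries in that term costs a factor $\cO(n^{-1/2})$.

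\begin{lemma}\label{lem:ward}
(a) If $a\ne b$, $k\ne l$ and $k+l\le4$, then $\mm(\partial_{ab}^k\db_{ab}^l)=\cO(n^{-1})$.

(b) $\mm(\partial_{12}^2\db_{12}^2)=2\,\mm(\partial_{12}\db_{12}\partial_{34}\db_{34})+2\,\mm(\partial_{12}\db_{14}\partial_{34}\db_{32})+\cO(n^{-1/2})$.
\end{lemma}

\begin{proof}
The function $F$ is invariant under $W\mapsto e^\Omega We^{-\Omega}$ for anti-Hermitian $\Omega$. Hence it is annihilated by $\sum_{a,b}\big([\Omega,W]_{ab}\partial_{ab}+[\Omega,W^\dagger]_{ba}\db_{ab}\big)$. This operator is complex linear in $\Omega$, so we may take for $\Omega$ a matrix unit. We get $L_{ij}F=0$, where
\[
L_{ij}=\sum_e\big(w_{je}\partial_{ie}-w_{ei}\partial_{ej}+\bar w_{ej}\db_{ei}-\bar w_{ie}\db_{je}\big).
\]
Its commutators are
\begin{equation}\label{eq:comm}
[\partial_{ab},L_{ij}]=\delta_{aj}\partial_{ib}-\delta_{bi}\partial_{aj},\qquad[\db_{ab},L_{ij}]=\delta_{bj}\db_{ai}-\delta_{ai}\db_{jb}.
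\end{equation}
For a monomial $\cD$ we have $\mm([\cD,L_{ij}])=-\E[L_{ij}\cD F]$. Apply \eqref{eq:cum} to the $4n$ terms on the right. The leading contributions cancel between the first and fourth summands, and between the second and third. With $K=1$ this gives
\begin{equation}\label{eq:ward}
\mm([\cD,L_{ij}])=\cO(n^{-1/2}).
\end{equation}

(a) By \eqref{eq:comm}, $[\cD,L_{ii}]=\nu_i(\cD)\cD$ for an integer $\nu_i(\cD)$. So \eqref{eq:ward} shows that $\mm(\cD)=\cO(n^{-1/2})$ whenever some $\nu_i(\cD)\ne0$. For $\cD=\partial_{ab}^k\db_{ab}^l$ we have $\nu_a=-\nu_b=k-l\neq0$. Repeating the computation for $L_{aa}$ with $K=2$, we get
\[
(k-l)\,\mm(\cD)=n^{-3/2}\sum_e\mm(\cD\cD_e)+\cO(n^{-1}).
\]
Here $\cD_e$ is a bounded combination of third derivatives in the entries $(a,e)$ and $(e,a)$. For $e\ne b$, every monomial of $\cD\cD_e$ still has $\nu_b\ne0$, so $\mm(\cD\cD_e)=\cO(n^{-1/2})$. The term $e=b$ is $\cO(1)$. This proves (a).

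(b) Apply \eqref{eq:ward} to the two identities
\begin{align*}
[\partial_{12}\partial_{32}\db_{12}^2,L_{13}]&=\partial_{12}^2\db_{12}^2-2\,\partial_{12}\partial_{32}\db_{12}\db_{32},\\
[\partial_{12}\partial_{34}\db_{12}\db_{32},L_{42}]&=-\partial_{12}\partial_{32}\db_{12}\db_{32}+\partial_{12}\partial_{34}\db_{14}\db_{32}+\partial_{12}\partial_{34}\db_{12}\db_{34},
\end{align*}
which follow from \eqref{eq:comm}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:two}}

The central step is that the fourth order term vanishes.

\begin{proposition}\label{prop:four}
We have $\mm(\partial_{12}^2\db_{12}^2)=\cO(n^{-1/6})$.
\end{proposition}

\begin{proof}
Write $Y_i=\mu_i(\cL)$, where $\mu_i$ is the signed measure in $(\zeta,t)$ given by \eqref{eq:obs}. It annihilates constants. Let $f_i,f_{ij}$ be the derivatives of $f$ at $(Y_1,\dots,Y_q)$. We evaluate each of the quantities
\begin{gather*}
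I_1=\frac1n\sum_{a,b}\E[w_{ab}\partial_{ab}F],\qquad I_2=\frac1{n^2}\sum_{a,b,c,d}\E[w_{ab}w_{cd}\partial_{ab}\partial_{cd}F],\\
I_3=\frac1n\sum_{a,b,c,d}\E[w_{ad}\bar w_{cd}w_{cb}\partial_{ab}F]
\end{gather*}
in two ways.

\emph{Integration by parts.} The functional $\mm$ is invariant under permutations of the index set. By \eqref{eq:cum} and \eqref{eq:multi}, up to errors $\cO(n^{-1/2})$,
\[
I_1=\mm(\partial_{12}\db_{12}),\qquad I_2=\mm(\partial_{12}\db_{12}\partial_{34}\db_{34}),\qquad I_3=\mm(\partial_{12}\db_{14}\partial_{34}\db_{32})+2\,\mm(\partial_{12}\db_{12}).
\]
In $I_3$, the first term comes from the indices with $a\ne c$ and $b\ne d$. The second comes from those with exactly one of the equalities $a=c$, $b=d$. The indices with both equalities contribute $\cO(n^{-1})$ to $I_2$ and $\cO(n^{-1/2})$ to $I_3$. Within each of the other classes, further coincidences concern a fraction $O(1/n)$ of the indices. By Lemma \ref{lem:ward}(b), it suffices to show that $I_1,I_2,I_3$ are $\cO(n^{-1/6})$.

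\emph{Computation of $I_1$.} By \eqref{eq:NH}, $NW=1-\eta^2Q+zN$. By \eqref{eq:small} and \eqref{eq:avg1},
\begin{equation}\label{eq:dil}
\mu_i(\tr NW)=\mu_i(1-|z_n|^2)+\cO(n^{-1/6})=\cO(n^{-1/6}).
\end{equation}
Hence $I_1=\sum_i\E[f_i\,\mu_i(\tr NW)]=\cO(n^{-1/6})$.

\emph{Computation of $I_2$.} By \eqref{eq:deriv},
\[
I_2=\sum_{i,j}\E\big[f_{ij}\,\mu_i(\tr NW)\,\mu_j(\tr NW)\big]-n^{-2}\sum_i\E\big[f_i\,\mu_i(\Tr NWNW)\big].
\]
The first sum is controlled by \eqref{eq:dil}. In the second, $\Tr NWNW=z^2\Tr N^2+\cO(n)$ by \eqref{eq:small}, and \eqref{eq:avg3} applies.

\emph{Computation of $I_3$.} We have $I_3=\sum_i\E[f_i\,\mu_i(\tr NWW^\dagger W)]$. Using both identities in \eqref{eq:NH}, together with \eqref{eq:small} and $\|W\|=\cO(1)$,
\[
\tr NWW^\dagger W=\tr W^\dagger W+z_n\tr W^\dagger+z^2\tr NW^\dagger+\cO(n^{-1/2}).
\]
The first two terms do not depend on $(\zeta,t)$, so $\mu_i$ annihilates them. Now $\tr NW^\dagger=n^{-1}\sum_{a,b}\bar w_{ab}N_{ab}$. By \eqref{eq:cum} with $K=1$ and by \eqref{eq:deriv},
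\[
\E[f_i\tr NW^\dagger]=-\E\big[f_i(\tr N)^2\big]+n^{-2}\sum_j\E\big[f_{ij}\,\mu_j'(\Tr NN')\big]+\cO(n^{-1/2}),
\]
where $\mu'_j$ acts on $(\zeta',t')$. Multiply by $z^2$ and apply $\mu_i$. The second term becomes $\cO(n^{-1/2})$ by \eqref{eq:avg2}. For the first, \eqref{eq:avg1} gives
\[
\mu_i\big(z^2(\tr N)^2\big)=\mu_i(|z_n|^4)+\cO(n^{-1/6})=\cO(n^{-1/6}).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $\sqrt n\,\tilde W$ be an independent Ginibre matrix, and let $W_\theta=W\cos\theta+\tilde W\sin\theta$. The matrices $\sqrt n\,W_\theta$ satisfy Assumptions \ref{ass} with moments bounded uniformly in $\theta$. So the preceding estimates hold uniformly for $\mm_\theta(\cD)=\E[(\cD F)(W_\theta)]$. We have
\[
\frac d{d\theta}\E F(W_\theta)=2\operatorname{Re}\sum_{a,b}\E\big[(\tilde w_{ab}\cos\theta-w_{ab}\sin\theta)(\partial_{ab}F)(W_\theta)\big].
\]
Apply the cumulant expansion with $K=3$ in $w_{ab}$, and Gaussian integration by parts in $\tilde w_{ab}$. The terms with second derivatives cancel. With bounded coefficients $c_{kl}(\theta)$, we are left with
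\[
\frac d{d\theta}\E F(W_\theta)=\sum_{a,b}\ \sum_{k+l\in\{3,4\}}c_{kl}(\theta)\,n^{-\frac{k+l}2}\,\mm_\theta(\partial_{ab}^k\db_{ab}^l)+\cO(n^{-1/2}).
\]
The terms with $a=b$ contribute $\cO(n^{-1/2})$. So do the terms with $a\ne b$ and $k\ne l$, by Lemma \ref{lem:ward}(a). The remaining terms have $k=l=2$ and contribute $\cO(n^{-1/6})$ by Proposition \ref{prop:four}. We integrate over $[0,\pi/2]$ and choose $\delta$ so small that $C\delta<1/6-1/7$.
\end{proof}

\section{Proof: Universality}\label{sec:pfmain}

Fix $\delta$ as in Theorem \ref{thm:two}. The notation of Lemma \ref{lem:analytic} now refers to $(A_n,\kappa_n)$, so that $\ell(\zeta,t)=\cL(\zeta,t)-\cL(\zeta,0)$. It remains to remove the regularization, which we do along the lines of \cite{TV15,CESedge}.

We use the following bound of Tao and Vu \cite[Theorem 2.1]{TV08}. For all $a,c>0$ there are $b,C>0$ such that
\[
\PP\big(\sigma_1(X+X_0)\le n^{-b}\big)\le Cn^{-a}
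\]
for every deterministic matrix $X_0$ with $\|X_0\|\le n^c$.

\begin{lemma}\label{lem:reg}
For every $\varrho\ge1$, $\int_{D_\varrho}\ell(\zeta,n^{-\delta})\,d^2\zeta\to0$ in probability.
\end{lemma}

\begin{proof}
Let $\tau=n^{-\delta/2}$ and $\mathcal B=\{\zeta\in D_\varrho:s_{1,n}(\zeta)\le\tau\}$. The nonnegative function
\[
\cL(\zeta,2\tau)-\cL(\zeta,\tau)=\sum_j\log\Big(1+\frac{3\tau^2}{s_{j,n}(\zeta)^2+\tau^2}\Big)
\]
is at least $\log(5/2)$ on $\mathcal B$. It is at most $3n$, and at most $3(\tau^2+\tau/s_{1,n})\cN$. Let $Y$ be its integral against a test function $h\ge\mathbf 1_{D_\varrho}$. By Lemma \ref{lem:tight} and \eqref{eq:count}, $\E^{\rm Gin}Y\le Cn^\epsilon\tau$ for every $\epsilon>0$. Since $Y$ is a local observable, Theorem \ref{thm:two} with $f(y)=y$ shows that the area of $\mathcal B$ satisfies $\E|\mathcal B|\le n^{-\delta/3}$ for large $n$.

By the bound of Tao and Vu, there is $b>1$ such that $\mathcal B'=\{\zeta\in D_\varrho:s_{1,n}(\zeta)\le n^{-b}\}$ has $\E|\mathcal B'|\le Cn^{-3}$. We split the integral into three parts.
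\begin{itemize}
\item Outside $\mathcal B$ we have $\ell(\cdot,n^{-\delta})\le n^{-2\delta}(1+\tau^{-2})\cN\le2n^{-\delta}\cN$. By \eqref{eq:count}, the mean of this part tends to zero.
\item On $\mathcal B\setminus\mathcal B'$ we have $\ell(\cdot,n^{-\delta})\le\ell(\cdot,1)\le C\cN\log n$. By \eqref{eq:count}, the mean of this part is at most $Cn^{\epsilon-\delta/3}\log n+o(1)$.
\item With probability tending to one, $\|X\|\le n^2$. Then $\cL(\cdot,1)$ and
$\cL(\cdot,0)=2n\log\kappa_n+2\sum_{\lambda\in\Lambda_n}\log|\cdot-\lambda|$
have norm $O(n\log n)$ in $L^2(D_\varrho)$. So the integral over $\mathcal B'$ is at most $C|\mathcal B'|^{1/2}n\log n$, which tends to zero in probability.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Girko's formula, $\sum_{\lambda\in\Lambda_n}h(\lambda)=\frac1{4\pi}\int\Delta h\,\cL(\cdot,0)$. By Lemma \ref{lem:reg}, the coordinates \eqref{eq:coord} of $(A_n,\kappa_n)$ therefore differ from
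\[
\frac1{4\pi}\int\Delta h\;\cL(\cdot,n^{-\delta}),\qquad\int h\,\big(\cL(\cdot,t)-\cL(\cdot,n^{-\delta})\big)
\]
by quantities that tend to zero in probability. These are local observables. For the Ginibre ensemble the coordinates are tight, by Lemma \ref{lem:tight}.

Given a subsequence, pass to a further one along which the Ginibre coordinates converge jointly in distribution. By Theorem \ref{thm:two}, the coordinates for $X$ converge to the same law. Interleave the two sequences of matrices. By Skorokhod's representation theorem, followed by sampling each matrix conditionally on its coordinates, we may assume that the coordinates of the interleaved sequence converge almost surely.

By Lemma \ref{lem:analytic}(b), its eigenvalue configurations converge almost surely. The limit has the law of $\Lambda$, so it has no point of integer modulus. By the same lemma, for every integer $\varrho$ the functions $\phi_k$ converge uniformly on $D_{\varrho/2}$. For $k\ge1$ their limits are bounded away from zero on $D_{\varrho/4}$, by Lemmas \ref{lem:analytic}(a) and \ref{lem:tight} applied to the Ginibre terms. Hence $s_k=\phi_{k-1}/\phi_k$ converges locally uniformly along the interleaved sequence.

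The two ensembles thus have the same limit along the subsequence, and Proposition \ref{prop:gin} identifies its law. Since the original subsequence was arbitrary, the theorem follows.
\end{proof}

\section{Discussion}\label{sec:disc}

Theorem \ref{thm:main} shows that the correlations between singular values and eigenvalues computed in \cite{Allard} for the Ginibre ensemble depend neither on bi-unitary invariance nor on the origin. They are marginals of one stationary family of random fields, which appears at every bulk point for every entry distribution in Assumptions \ref{ass}. A second family appears at the edge.

The triangular construction also explains the two scales for these matrices. By \eqref{eq:heur}, every eigenvalue multiplies the expected squared Hilbert--Schmidt norm of the resolvent by approximately $1+|\lambda-w|^{-2}$. In the bulk, each doubling of the distance from $w$ therefore contributes a factor $4$. Over distances up to $\sqrt n$ this produces the ratio $n$ observed in \cite{Allard} between the smallest squared eigenradius and the smallest squared singular value. At the edge only half of each annulus is occupied, and the ratio becomes $\sqrt n$. Formula \eqref{eq:cond} is the exact relation that remains in the limit.

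Our results have several limitations. They give convergence in distribution, not pointwise convergence of correlation functions, which need not exist for discrete entries. We have not treated real entries or entries with only finitely many moments, and the exponent $1/7$ in Theorem \ref{thm:two} is not meant to be optimal. We expect that the bulk fields also describe the P\'olya ensembles of \cite{Allard} away from the origin, but we have not proved this.

\end{document}
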